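\documentclass{amsart}
\usepackage{amssymb, amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Ecyl}{\mathcal{E}_{\mathrm{cyl}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Td}{T_{\mathrm{deg}}}
\DeclareMathOperator{\dist}{dist}

\title{Mean curvature flow is Morse outside codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Call a mean curvature flow Morse if its singularities are spherical or
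non-degenerate cylindrical and occur at distinct times. We show that the closed
surfaces in $\R^3$ whose flow is not Morse form a set of codimension one, and
that this is sharp. The same holds in all dimensions among flows with only
multiplicity one spherical and cylindrical singularities, in particular among
mean convex flows. Thus all but countably many flows in a generic one-parameter
family have finitely many singularities. Up to and including the first
degenerate time, we also show that $J$ simultaneous singularities of nullities
$d_1,\dots,d_J$ occur in codimension at least $J-1+\sum d_j(d_j+1)/2$.
\end{abstract}

\maketitle

\section{Introduction}
A family of hypersurfaces $N_t\subset\R^{n+1}$, $n\geq2$, is a mean curvature
flow if its normal velocity is its mean curvature vector. A closed hypersurface
becomes singular in finite time, and is then evolved as a weak solution. The
mildest singularities are modelled on a multiplicity one sphere or cylinder
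$\R^k\times S^{n-k}$. No others occur for mean convex hypersurfaces, by
White~\cite{W03,W15}, or for embedded spheres in $\R^3$, by
Bamler--Kleiner~\cite{BK23} and Brendle~\cite{B16}. The same is true for an open
and dense set of closed surfaces in $\R^3$, by \cite{CCMS24,CCS23,BK23}, following
a program of Colding--Minicozzi~\cite{CM12}.

Sun--Xue~\cite{SX22}, extending work of Angenent--Vel\'azquez~\cite{AV97}, showed
that at a cylindrical singularity the rescaled flow bends away from the cylinder
at rate $1/\tau$ in exactly $\ell$ of the $k$ axial directions, for some
$0\leq\ell\leq k$. We call $d=k-\ell$ the \emph{nullity} of the singularity, and
give spherical singularities nullity zero. A singularity is \emph{degenerate} if
$d>0$. By Sun--Wang--Xue~\cite{SWX25}, singularities of nullity zero are isolated,
and they change the topology as Morse critical points do.

Ilmanen~\cite{I03} conjectured that a generic flow has isolated singularities.
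Building on Sz\'ekelyhidi's work \cite{Sz26a,Sz26b},
Daniels-Holgate--Hershkovits--Sz\'ekelyhidi~\cite[Theorem 1]{DHS26} recently
proved that if a compact flow has only multiplicity one spherical and
cylindrical singularities, then arbitrarily $C^2$-small perturbations of its
initial condition have no degenerate singularities. The exceptional initial data
therefore form a closed nowhere dense set. Such a set could still have positive
measure, or meet every nearby path in an uncountable set, and it is asked in
\cite{DHS26} what happens in generic families of flows. For families of smooth
functions the answer comes from Thom's transversality theorem, and is the
starting point of Cerf theory~\cite{C70}: the functions that are not Morse, or
have a repeated critical value, have codimension one. We prove the corresponding
statement for the flow.

\bigskip

We say that a flow is \emph{Morse} if all its singularities are multiplicity one
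spheres or cylinders of nullity zero, and no two occur at the same time. A Morse
flow is determined by its initial condition and has finitely many singular
points.

Genericity will be meant in the measure theoretic sense of prevalence
\cite{HSY92}. Let $\Sigma$ be a closed $n$-manifold, and fix any open set
$O\subset\Sigma$ that meets every component. Fix linearly independent
$h_1,h_2,\ldots\in C_c^\infty(O,\R^{n+1})$ whose span $\cD$ is uniformly dense in
$C_c^\infty(O,\R^{n+1})$, scaled so that $\sum_j\|h_j\|_{C^r}<\infty$ for all
$r$. ``Almost every $h$'' refers to
\[
 h=\sum_j\xi_jh_j,\qquad \xi_j\text{ independent and uniform in }[-1,1].
\]
Such an $h$ is smooth and vanishes outside $O$, and every $C^\infty$-neighborhood
of $0$ has positive probability.

\begin{theorem}\label{thm:main}
Let $\iota_s:\Sigma\to\R^{n+1}$, $s\in[0,1]^p$, be a smooth family of embeddings.
Suppose either that $n=2$, or that the flows starting from the $\iota_s$ have only
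multiplicity one spherical and cylindrical singularities. Then for almost every
sufficiently small $h$ the set
\[
 Z=\{s:\text{the flow starting from }\iota_s+h\text{ is not Morse}\}
\]
is empty if $p=0$, and is compact with $\sigma$-finite $(p-1)$-dimensional
Hausdorff measure if $p\geq1$. In particular $Z$ is countable if $p=1$.

The dimension $p-1$ is optimal. For all $n\geq2$ and $p\geq1$ there is a mean
convex family such that $\cH^{p-1}(Z)>0$ for every small perturbation of the
family.
\end{theorem}

The case $p=0$ contains \cite[Theorem 1]{DHS26}. It adds that almost every
perturbation works, that the perturbation can be confined to $O$, and that the
singular times are distinct. The case $p=1$ gives the following.

\begin{cor}\label{cor:path}
Consider an isotopy of closed surfaces in $\R^3$, or of closed mean convex
hypersurfaces in $\R^{n+1}$, whose two ends have Morse flows. It can be smoothly
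approximated, with the ends fixed, by an isotopy along which all but countably
many flows are Morse.
\end{cor}

We also obtain information about the exceptional flows. Let $\Td\in(0,\infty]$ be
the first time at which a flow has a degenerate singularity.

\begin{theorem}\label{thm:strata}
Let $\iota_s$, $s\in[0,1]^p$, be a smooth family of embeddings whose flows have
only multiplicity one spherical and cylindrical singularities. Then the following
holds for almost every sufficiently small $h$. Given $J\geq1$ and
$d_1,\dots,d_J\geq0$, put
\begin{equation}\label{eq:c}
 c=J-1+\sum_{j=1}^J\frac{d_j(d_j+1)}2 .
\end{equation}
The set of $s$ for which the flow starting from $\iota_s+h$ has, at a common time
$t\leq\Td$, distinct singular points of nullities $d_1,\dots,d_J$, has
$\sigma$-finite $\cH^{p-c}$-measure. It is empty if $c>p$.
\end{theorem}

The number \eqref{eq:c} is the codimension of the corresponding condition on the
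critical points of a function. It follows that \emph{every} flow in a generic
$p$-parameter family has at most $p+1$ singular points at each time $t\leq\Td$.
So a curve of singularities at the first singular time, as for the marriage ring,
has infinite codimension. In a generic one-parameter family, a flow with
$\Td<\infty$ has exactly one singular point at time $\Td$, and its nullity is one.

One would like to have Theorem~\ref{thm:strata} at all times, and to know that
the exceptional flows in a generic family also have finitely many singularities.
We do not prove either statement. The restriction $t\leq\Td$ comes from the
controllability theorem of \cite{DHS26}, which is not available past a degenerate
singularity. We also do not claim that \eqref{eq:c} is attained when some
$d_j\geq2$. Theorem~\ref{thm:main} concerns the whole flow and has no such
restriction.

\subsection*{Outline of the proof}
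In \cite{Sz26b,DHS26} degenerate singularities are removed by successive
perturbations, one type and one region at a time. Each step uses the growing
modes that are linear in the degenerate directions, a H\"older separation
estimate, and a covering argument. We instead record the position, axis and null
space of a singularity as additional variables. We show that the pairs consisting
of an initial condition and such a marking lie in countably many Lipschitz
graphs, whose codimension is the number of modes that can be detected at the
singularity. The bound \eqref{eq:c} is this number minus the dimension of the
space of markings.

The main estimate, Proposition~\ref{prop:cone}, compares two flows having the
same marked singularity. Their difference is $O(\tau^{-3/2})$. The neutral modes
of the linearized equation behave like $1$, $\tau^{-1}$ or $\tau^{-2}$, so the
first two kinds cannot dominate the difference at any large time, and neither can
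the growing modes. The use of neutral modes is what produces the terms
$d_j(d_j+1)/2$. Errors from outside the cylindrical region are controlled by a
Lipschitz estimate for the weak flow, proved in Section~\ref{sec:lip}. In
Section~\ref{sec:transverse} we produce all the forbidden modes by initial
perturbations, using the linear controllability theorem of \cite{DHS26}. This is
an essential input, but the nonlinear perturbation scheme of that paper is not
used. In Section~\ref{sec:R3} we treat non-cylindrical singularities in $\R^3$ by
adapting the density drop argument of Chodosh--Choi--Mantoulidis--Schulze
\cite{CCMS24b,CCMS24c}.

\section{Preliminaries}
Let $\cE$ be the space of smooth embeddings $\iota:\Sigma\to\R^{n+1}$, with the
$C^\infty$ topology. A \emph{flow} is a unit-regular cyclic integral Brakke flow.
We write $\cN$ for its space-time track and $N_t$ for its time slices. On the
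regular part $\nu$ is the outer normal, and the velocity is $-H\nu$. Let
$\Ecyl\subset\cE$ consist of the embeddings from which there is a flow with only
multiplicity one spherical and cylindrical singularities.

By \cite{HW20,BL25} the flow from $\iota\in\Ecyl$ is unique, and $\Ecyl$ is open
(see \cite[Theorem 6]{DHS26}). By compactness and local regularity, if
$\iota_i\to\iota\in\Ecyl$, then the tracks converge in the Hausdorff sense, and
smoothly away from the singular set of the limit.

A singular point of nullity zero is isolated in space-time, and every nearby flow
has exactly one singular point near it, again of nullity zero. See
\cite{SWX25,SX26} and \cite[Theorem 4]{DHS26} for cylinders, and \cite{H84} for
spheres. This has the following consequences. The Morse condition is open. The
flows without degenerate singularities form an open subset of $\Ecyl$, on which
the number of singular points is finite and locally constant. If $\Td<\infty$,
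then there is a degenerate singularity at time $\Td$. For each $t<\Td$ there are
only finitely many singular points up to time $t$.

\subsection{Arrival times}
The next statement follows from the uniform mean convex neighborhood theorem of
Bamler--Lai~\cite[Theorem 1.15]{BL25}, whose hypothesis is an open condition at
one time slightly before the singularity. For $n=2$ see also \cite{CHH22}.

\begin{theorem}\label{thm:BL}
Let $(x_0,t_0)$ be a singular point of the flow from $\iota\in\Ecyl$. There are a
ball $B\ni x_0$ and an open interval $I\ni t_0$ such that, for all initial data
near $\iota$, the track in $B\times I$ is the graph $\{t=u(x)\}$ of a continuous
function $u:B\to I$, and $H\neq0$ at its regular points.
\end{theorem}

We call $u$ an \emph{arrival time}. The following is a form of the comparison
principle of Evans--Spruck~\cite{ES91}. The expansion used in the proof is due to
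Colding--Minicozzi~\cite{CM16} in the mean convex case.

\begin{lemma}\label{lem:touch}
Let $u_1,u_2$ be arrival times defined near $x$, and let $\zeta$ be a smooth
function with $0<\zeta'(u_1(x))<1$. Then we cannot have $\zeta\circ u_1\leq u_2$
near $x$ with equality at $x$.
\end{lemma}
\begin{proof}
Near a regular point an arrival time $u$ is smooth, $|\nabla u|=1/|H|$, and the
trace of $\nabla^2u$ over $(\nabla u)^\perp$ is $-1$. At a singular point the
tangent flow is unique \cite{CM15}. Its track is the graph of
$-|\Pi\xi|^2/2m$, where $\Pi$ is the orthogonal projection onto a subspace of
dimension $m+1\geq2$. The rescaled tracks are graphs of continuous functions
vanishing at $0$, and they converge to this graph in the local Hausdorff sense.
So the functions converge locally uniformly, that is,
\[
 u(x+\xi)=u(x)-\frac{|\Pi\xi|^2}{2m}+o(|\xi|^2).
\]

Suppose that $\zeta\circ u_1$ touches $u_2$ from below at $x$, and write
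$a=\zeta'(u_1(x))$. Then $a\nabla u_1=\nabla u_2$ at $x$, so the two points are
both regular or both singular. If they are regular, tracing the Hessians over the
common tangent plane gives $-a\leq-1$. If they are singular, we get
$a\Pi_1/m_1\geq\Pi_2/m_2$. Comparing ranks gives $m_2\leq m_1$, and comparing
largest eigenvalues gives $a\geq m_1/m_2\geq1$. Both cases contradict $a<1$.
\end{proof}

\subsection{The normal form}
Suppose that $(0,0)$ is a singular point modelled on $\R^k\times S^m(\varrho)$,
where $0\leq k<n$, $m=n-k$ and $\varrho=\sqrt{2m}$. Let
$M_\tau=e^{\tau/2}N_{-e^{-\tau}}$ be the rescaled flow. We use coordinates
$(y,z)\in\R^k\times\R^{m+1}$, and write $\theta$ for points of the unit sphere
$S^m$. The norm $\|\cdot\|$, the inner product of functions, and the spaces $H^j$
on $\R^k\times S^m$ refer to the measure $e^{-|y|^2/4}dy\,d\theta$. For
$0\leq\ell\leq k$ put
\[
 q(y)=\frac\varrho4\sum_{i=1}^\ell(y_i^2-2).
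\]
A small constant $\epsilon_0=\epsilon_0(n)>0$ will be fixed in
Section~\ref{sec:cone}.

\begin{defn}\label{defn:normal}
The singularity is \emph{in $(k,\ell)$-normal form from time $T_0$} if for all
$\tau\geq T_0$ the part of $M_\tau$ in $\{|y|\leq10\sqrt\tau,\ |z|\leq\sqrt\tau\}$
is a radial graph $z=\rho(y,\theta,\tau)\theta$ over $\{|y|\leq10\sqrt\tau\}$, on
which
\begin{equation}\label{eq:normal}
 \frac\varrho2\leq\rho\leq8\varrho,\qquad |\nabla\rho|\leq\epsilon_0,\qquad
 \|\rho-\varrho-\tau^{-1}q\|\leq\tau^{-3/2}.
\end{equation}
\end{defn}

This condition depends on the coordinates only through the \emph{axis}
$Y=\R^k\times\{0\}$ and the \emph{null space} $Y''\subset Y$, which is spanned by
the directions $y_{\ell+1},\dots,y_k$ and has dimension $d=k-\ell$.

\begin{theorem}[\cite{SX22}]\label{thm:SX}
Every multiplicity one spherical or cylindrical singularity is, in suitable
coordinates, in $(k,\ell)$-normal form from some time on.
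\end{theorem}

For $\ell>0$ this follows from \cite[Theorems 1.2 and 1.3]{SX22}. They state that
for every $K$ and $\vartheta<1$ the flow is graphical on $B_{K\sqrt\tau}$, that
$\|\rho-\varrho-\tau^{-1}q\|=O(\tau^{-1-\vartheta})$, and that $\rho$ is
$O(\tau^{-\vartheta})$-close in $C^1$ to $\varrho(1+2q/\varrho\tau)^{1/2}$. For
$\ell=0<k$ they give exponential decay of $\rho-\varrho$ in $C^1(B_{K\sqrt\tau})$
for some $K>0$. Pseudolocality over a fixed rescaled time interval then gives
$C^1$ convergence to zero for any $K$, and the added region has exponentially
small measure. See also \cite{Sz26b} and \cite[Section 2.1]{DHS26}. For $k=0$ the
convergence to the sphere is exponential \cite{H84,Se08}.

\subsection{The linearized equation}
A \emph{Jacobi field} is a solution of $\partial_t\phi=\Delta\phi+|A|^2\phi$ on
the regular part of a flow. We use the following result of
\cite[Lemma 50, Proposition 54, and the paragraph before Proposition 56]{DHS26},
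which rests on the backwards uniqueness theorem proved there.

\begin{theorem}[\cite{DHS26}]\label{thm:DHS}
Suppose that $N_0$ and $N_{t_1}$ are smooth, and that all singularities in between
are spherical or non-degenerate cylindrical. For each $\phi_0\in C^\infty(N_0)$
there is a unique Jacobi field on $[0,t_1]$ with initial value $\phi_0$ such that
$|\phi|/(1+|H|)$ is bounded. The map $\cP_{t_1}:\phi_0\mapsto\phi(\cdot,t_1)$ is
bounded for the supremum norms, and has dense range in $C^0(N_{t_1})$.
\end{theorem}

Spherical singularities cause no difficulty here, since each one simply removes a
component that is smooth until it disappears. For $h\in\cD$ we abbreviate
$\cP_{t_1}h=\cP_{t_1}\langle h,\nu\rangle$.

\begin{lemma}\label{lem:dense}
In this setting, with $t_1>0$, the space $\cP_{t_1}\cD$ is dense in
$C^0(N_{t_1})$.
\end{lemma}
\begin{proof}
Composing with the solution map from a small positive time to $t_1$, we may assume
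that the flow is smooth on $[0,t_1]$. Let $\mu$ be a measure annihilating
$\cP_{t_1}\cD$. Solve the conjugate equation
$(\partial_t+\Delta+|A|^2-H^2)f=0$ backwards from $\mu$, so that
$\int\cP_{t_1}\phi_0\,d\mu=\int_{N_0}\phi_0f$ for all $\phi_0$. Then $f(\cdot,0)$
vanishes on $\iota(O)$. By space-like unique continuation, a solution that
vanishes on an open subset of a time slice vanishes on that component of the
slice. This needs the equation only for $t\geq0$, see \cite[Theorem 3.3.3]{V08}.
Thus $f(\cdot,0)=0$, so $\mu$ annihilates the whole range of $\cP_{t_1}$, and
$\mu=0$.
\end{proof}

\subsection{A criterion for finite codimension}
We say that $\cZ\subset\cE$ has \emph{codimension at least $c$} if the following
holds. For every smooth family $\iota_s$, $s\in[0,1]^p$, and almost every $h$, the
set $\{s:\iota_s+h\in\cZ\}$ has $\sigma$-finite $\cH^{p-c}$-measure, and is empty
if $p<c$. This property is preserved by countable unions.

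\begin{defn}
Let $G$ be a finite dimensional manifold and $\hat\cZ\subset\cE\times G$. A
nonzero $h\in\cD$ is a \emph{secant direction} at $(\iota,g)\in\hat\cZ$ if there
are sequences $(\iota_i,g_i)$, $(\tilde\iota_i,\tilde g_i)$ in $\hat\cZ$ converging
to $(\iota,g)$, and positive numbers $\gamma_i\to0$, such that
\[
 \gamma_i^{-1}(\tilde\iota_i-\iota_i)\to h\ \text{ uniformly},\qquad
 \gamma_i^{-1}\dist(g_i,\tilde g_i)\to0.
\]
\end{defn}

\begin{lemma}\label{lem:criterion}
Suppose that for each point of $\hat\cZ$ there is a subspace $\cF\subset\cD$ of
dimension $\dim G+c$ containing no secant direction at that point. Then the
projection of $\hat\cZ$ to $\cE$ has codimension at least $c$.
\end{lemma}
\begin{proof}
Each point has a neighborhood in $\hat\cZ$ on which, in a chart of $G$,
\begin{equation}\label{eq:graph}
 \|\tilde\iota-\iota\|_{C^0}\leq C\big(\dist_{C^0}(\tilde\iota-\iota,\cF)
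 +|\tilde g-g|\big).
\end{equation}
Otherwise take violating pairs with $C\to\infty$, and set
$\gamma_i=\|\tilde\iota_i-\iota_i\|_{C^0}$. Since $\cF$ is finite dimensional, a
subsequence yields a secant direction in $\cF$. Countably many such neighborhoods
cover $\hat\cZ$, so it suffices to treat one, with $g$ bounded in the chart. Its
closure $\mathcal A$ in $C^0\times\R^{\dim G}$ still satisfies \eqref{eq:graph}.

Choose $K$ with $\cF\subset\operatorname{span}(h_1,\dots,h_K)\cong\R^K$, and fix
$\xi_j$ for $j>K$. Consider the set of $(s,\xi,g)$, $\xi\in[-1,1]^K$, for which
$(\iota_s+h,g)\in\mathcal A$. By \eqref{eq:graph}, on this set the map
\[
 (s,\xi,g)\mapsto(s,\ \xi\bmod\cF,\ g)\in\R^{p+K-c}
\]
is injective with a Lipschitz inverse. So the set has finite
$\cH^{p+K-c}$-measure, and so does its projection to the $(s,\xi)$ variables. If
$p<c$, the further projection to $\R^K$ is a null set. If $p\geq c$, Eilenberg's
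inequality \cite[2.10.25]{F69} shows that the slice over almost every
$\xi\in\R^K$ has finite $\cH^{p-c}$-measure. The slices in question are slices of
one compact subset of $[0,1]^p\times[-1,1]^{\mathbb N}$, so these conditions are
Borel in $(\xi_j)_{j\geq1}$. Fubini's theorem completes the proof.
\end{proof}

\section{Dependence of the flow on the initial condition}\label{sec:lip}
In this section we fix $\iota\in\Ecyl$, with track $\cN$ and singular set $\cS$,
and two sequences $\iota_i,\tilde\iota_i\to\iota$ with tracks
$\cN^i,\tilde\cN^i$. We compare the two flows by a time shift near $\cS$, and by a
normal graph elsewhere. This combination also appears in \cite{HW20} and in the
barriers of \cite{Sz26a}.

Cover $\cS$ by finitely many of the sets $B\times I$ from Theorem~\ref{thm:BL}, and
let $\cW$ be an open neighborhood of $\cS$ whose closure is a compact subset of
their union. For large $i$ define
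\[
 \sigma_i(x,t)=\tilde u_i(x)-u_i(x)\qquad\text{on }\cN^i\cap\overline\cW,
\]
in terms of the local arrival times of the two flows. These differences tend to
zero uniformly, so the definitions on overlapping sets agree. On any compact set
disjoint from $\cS$, and for large $i$, the slice $\tilde N^i_t$ is the normal
graph of a function $\eta_i$ over $N^i_t$. The $\eta_i$ satisfy linear parabolic
equations whose coefficients converge smoothly to those of the Jacobi equation.

Choose a smooth positive function $\Phi$ on $\cN\setminus\cS$ that equals $|H|$
near $\overline\cW$, and extend it smoothly to a neighborhood of
$\cN\setminus\cS$. Since $|\nabla u|=1/|H|$, the mean value theorem gives
\begin{equation}\label{eq:compare}
 |\eta_i|=(1+o(1))\,\Phi\,|\sigma_i|
\end{equation}
uniformly on compact subsets of $\overline\cW\setminus\cS$. Since $H$ is a Jacobi
field and $\cN\setminus\cW$ is compact, we can fix $\Lambda>0$ with
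\begin{equation}\label{eq:super}
 (\partial_t-\Delta-|A|^2)(e^{\Lambda t}\Phi)>0\qquad\text{on }\cN\setminus\cS.
\end{equation}
A similar supersolution is used in \cite[Lemma 47]{DHS26}.

\begin{prop}\label{prop:lip}
There is a constant $C_1$, depending only on $\iota,\cW,\Phi$, with the following
property. Let $t_1\geq0$ be a time at which $\cN$ is smooth, and let
$b_i=\sup_{N^i_{t_1}}|\eta_i|/\Phi$. Then for large $i$
\[
 |\sigma_i|\leq C_1b_i\qquad\text{on }\cN^i\cap\cW\cap\{t\geq t_1\}.
\]
On each compact subset of $\{t\geq t_1\}\setminus\cS$ we also have
$|\eta_i|\leq C_1b_i\Phi$ for large $i$.
\end{prop}
\begin{proof}
Working in $\{t\geq t_1\}$, set
\[
 \mu_i=\max\Big\{\max_{\cN^i\cap\overline\cW}e^{-\Lambda t}|\sigma_i|,\
 \max_{\cN^i\setminus\cW}e^{-\Lambda t}|\eta_i|/\Phi\Big\}.
\]
By \eqref{eq:compare}, on each compact set disjoint from $\cS$,
\begin{equation}\label{eq:etabound}
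 |\eta_i|\leq(1+o(1))\mu_ie^{\Lambda t}\Phi .
\end{equation}
The flows become extinct in bounded time, so it is enough to show that
$\mu_i\leq2e^{-\Lambda t_1}b_i$ for large $i$. Suppose that this fails along a
subsequence.

We claim that $e^{-\Lambda t}|\sigma_i|$ has no positive local maximum in
$\cW\cap\{t>t_1\}$. At such a point let $a=e^{-\Lambda t}\sigma_i$, and define
$\zeta(t)=t+ae^{\Lambda t}$, so that $\zeta'=1+\Lambda\sigma_i$ there. If $a<0$,
then $\zeta\circ u_i$ touches $\tilde u_i$ from below, and $0<\zeta'<1$ for large
$i$. If $a>0$, then $\zeta^{-1}\circ\tilde u_i$ touches $u_i$ from below, and
$\zeta'>1$. Both cases contradict Lemma~\ref{lem:touch}.

So $\mu_i$ is attained at a point $X_i$ that lies outside $\cW$ or at time $t_1$.
After passing to a subsequence, $X_i\to X\in\cN\setminus\cS$, and
\begin{equation}\label{eq:attain}
 |\eta_i|=(1+o(1))\mu_ie^{\Lambda t}\Phi\qquad\text{at }X_i.
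\end{equation}
If $X$ is at a time later than $t_1$, then by \eqref{eq:etabound} and interior
estimates $\eta_i/\mu_i$ subconverges to a Jacobi field $\phi$ with
$|\phi|\leq e^{\Lambda t}\Phi$, and equality holds at $X$. This contradicts
\eqref{eq:super}. Suppose then that $X$ is at time $t_1$. The flows are closed and
uniformly smooth on a fixed interval starting at $t_1$, where the usual maximum
principle gives $|\eta_i|/\Phi\leq e^{C(t-t_1)}b_i$. With \eqref{eq:attain} this
gives $\mu_i\leq(1+o(1))e^{-\Lambda t_1}b_i$, again a contradiction.
\end{proof}

\begin{cor}\label{cor:lin}
Suppose that $\gamma_i^{-1}(\tilde\iota_i-\iota_i)\to h\in\cD$ uniformly, where
$\gamma_i\to0^+$. Let $t_1<\Td(\iota)$ be a time at which $\cN$ is smooth. Then
$\eta_i/\gamma_i\to\cP_{t_1}h$ uniformly at time $t_1$, and
\[
 \limsup_{i\to\infty}\ \gamma_i^{-1}\sup_{\cN^i\cap\cW\cap\{t\geq t_1\}}|\sigma_i|
 \leq C_1\sup_{N_{t_1}}\frac{|\cP_{t_1}h|}\Phi .
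\]
\end{cor}
\begin{proof}
At time zero, $\eta_i/\gamma_i\to\langle h,\nu\rangle$ uniformly. By the maximum
principle, on a short time interval $\eta_i/\gamma_i$ converges uniformly to the
Jacobi field with this initial value. By Proposition~\ref{prop:lip}, applied from
time zero, any subsequence subconverges on $\cN\setminus\cS$ to a Jacobi field
with $|\phi|\leq C\Phi\leq C'(1+|H|)$. The uniqueness in Theorem~\ref{thm:DHS}
shows that $\phi(\cdot,t_1)=\cP_{t_1}h$. Now apply Proposition~\ref{prop:lip} from
time $t_1$.
\end{proof}

It will matter that this bound involves the size of the Jacobi field at time
$t_1$, rather than the size of $h$, and that $C_1$ does not depend on $t_1$.

\section{Comparing two flows with the same singularity}\label{sec:cone}
In this section constants depend only on $n$. The linearization of the rescaled
flow at the cylinder is
\[
 L=\Delta_y-\tfrac12y\cdot\nabla_y+\tfrac1{2m}\Delta_\theta+1 .
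\]
The product of a Hermite polynomial of degree $a$ and a spherical harmonic of
degree $b$ has eigenvalue $1-\frac a2-\frac{b(b+m-1)}{2m}$. We decompose $L^2$
orthogonally as $E_+\oplus E_0\oplus E_1\oplus E_-$, where
\begin{align*}
 E_+&=\operatorname{span}\{1,\ y_i,\ \theta_\alpha\},\\
 E_0&=\operatorname{span}\{y_i\theta_\alpha\}\oplus
      \operatorname{span}\{y_iy_j-2\delta_{ij}: j>\ell\},\\
 E_1&=\operatorname{span}\{y_iy_j-2\delta_{ij}: i,j\leq\ell\}.
\end{align*}
Then $L\geq\frac12$ on $E_+$, $L=0$ on $E_0\oplus E_1$, and $L\leq-\frac1n$ on
$E_-$. Let $\Pi_E$ be the projection onto $E=E_+\oplus E_0$. We have
\begin{equation}\label{eq:dimE}
 \dim E=(n+2)+k(m+1)+\ell d+\frac{d(d+1)}2 .
\end{equation}
Let $\chi=\chi_0(|y|/\sqrt\tau)$ be a cutoff function that equals $1$ for
$|y|\leq5\sqrt\tau$ and vanishes for $|y|\geq6\sqrt\tau$. When $k=0$ we have
$\chi=1$.

\begin{prop}\label{prop:cone}
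There are $\epsilon_0,T_*,C_2>0$ with the following property. Suppose that two
flows are in $(k,\ell)$-normal form at $(0,0)$ from time $T_0$, in the same
coordinates, with radial functions $\rho,\tilde\rho$. Let
$T\geq\max\{T_*,T_0+2\}$ and $\omega\geq0$. Suppose that whenever a point $(x,t)$
of the first flow corresponds to a point on the graph of $\rho(\cdot,\tau)$ with
$\tau\geq T$, the second flow passes through $x$ at a time within $\omega$ of $t$.
Then at time $T$ the function $w=\chi(\tilde\rho-\rho)$ satisfies
\begin{equation}\label{eq:cone}
 \|\Pi_Ew\|\leq C_2\big(\|w-\Pi_Ew\|+\omega e^{-2T}\big).
\end{equation}
\end{prop}

The proof is an invariant cone argument, of a kind that is familiar from the study
of blowup for semilinear heat equations. See in particular the work of Fermanian
Kammerer--Zaag~\cite{FZ00} on the difference of two solutions. We first derive the
equation for $w$.

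\subsection{The equation for the difference}
The radial function of a rescaled flow satisfies
\begin{equation}\label{eq:radial}
\begin{split}
 \partial_\tau\rho={}&\Delta_y\rho-\tfrac12y\cdot\nabla_y\rho
 +\rho^{-2}\Delta_\theta\rho+\frac\rho2-\frac m\rho\\
 &-\frac{\nabla^2\rho(V,V)+\rho^{-3}|\nabla_\theta\rho|^2}
 {1+|\nabla_y\rho|^2+\rho^{-2}|\nabla_\theta\rho|^2},
 \qquad V=\nabla_y\rho+\rho^{-2}\nabla_\theta\rho,
\end{split}
\end{equation}
where derivatives are taken on $\R^k\times S^m$. By \eqref{eq:normal} and interior
estimates for the unrescaled flow,
\begin{equation}\label{eq:Cj}
 |\nabla^j\rho|+|\nabla^j\tilde\rho|\leq C_j\qquad
 \text{for }|y|\leq9\sqrt\tau,\ \tau\geq T-1,
\end{equation}
with $C_j$ independent of $\epsilon_0\leq1$. Interpolation gives
$|\nabla^2\rho|\leq C\epsilon_0^{1/2}$ on $\{|y|\leq8\sqrt\tau\}$. So if
$\epsilon_0$ is small, then on this part of $M_\tau$
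\begin{equation}\label{eq:Hlower}
 |H|\geq C^{-1}.
\end{equation}

Cut off $\rho-\varrho$ and $\tilde\rho-\varrho$ between $|y|=8\sqrt\tau$ and
$|y|=9\sqrt\tau$, using a function of $|y|/\sqrt\tau$. This gives functions
$\rho_0,\rho_1$ on all of $\R^k\times S^m$, equal to $\varrho$ for large $|y|$. Let
$\cL=\cL_\tau$ be the linearization of the right hand side of \eqref{eq:radial} at
$(1-s)\rho_0+s\rho_1$, averaged over $s\in[0,1]$. Then $v=\tilde\rho-\rho$
satisfies $\partial_\tau v=\cL v$ for $|y|\leq8\sqrt\tau$.

\begin{lemma}\label{lem:F}
For $\tau>T$ we have $\partial_\tau w=\cL w+F$, where
\[
 \|F\|\leq\beta(\tau):=C\omega e^{-2\tau}\big(1+(\tau-T)^{-1/2}\big).
\]
\end{lemma}
\begin{proof}
We first claim that $|v|\leq C\omega e^\tau$ for $|y|\leq7\sqrt\tau$ and
$\tau\geq T$. If $\omega e^\tau\geq\frac1{20}$, this follows from
\eqref{eq:normal}. Otherwise let $(x,t)$ be the point of the first flow
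corresponding to $(y,\theta,\tau)$. The second flow passes through $x$ at a time
$\tilde t=-e^{-\tilde\tau}$ with $|\tilde t-t|\leq\omega$, so
$|\tilde\tau-\tau|\leq\frac1{10}$. Thus $x$ lies on the graph of
$\tilde\rho(\cdot,\tilde\tau)$ after rescaling. By \eqref{eq:Cj}, the unrescaled
radial function of the second flow moves with speed at most $Ce^{\tau/2}$ between
the times $t$ and $\tilde t$. Hence $e^{-\tau/2}|v|\leq Ce^{\tau/2}\omega$, as
claimed.

Interior estimates for the linear equation, in unrescaled coordinates, now give
$|\nabla v|\leq C\omega e^\tau(1+(\tau-T)^{-1/2})$ for $|y|\leq6\sqrt\tau$. The
function $F$ is bounded by $C(|v|+|\nabla v|)$, and is supported where
$5\sqrt\tau\leq|y|\leq6\sqrt\tau$. The indicator function of this region has norm
at most $C\tau^ke^{-25\tau/8}\leq Ce^{-3\tau}$.
\end{proof}

Define the symmetric operator
\[
 B=-2\varrho^{-3}q(y)(\Delta_\theta+m).
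\]
It annihilates the functions $y_i\theta_\alpha$, and acts on functions of $y$ as
multiplication by $-\frac14\sum_{i\leq\ell}(y_i^2-2)$. In one variable,
\begin{align*}
 (y^2-2)y&=(y^3-6y)+4y,\\
 (y^2-2)^2&=(y^4-12y^2+12)+8(y^2-2)+8,
\end{align*}
where $y^3-6y$ and $y^4-12y^2+12$ are Hermite polynomials. So the projection of
$B(y_iy_j-2\delta_{ij})$ to $\ker L$ is $-r(y_iy_j-2\delta_{ij})$, where
$r\in\{0,1,2\}$ counts how many of the two indices are at most $\ell$. Therefore
the compression $B_0$ of $B$ to $\ker L$ preserves $E_0$ and $E_1$, and
\begin{equation}\label{eq:B0}
 B_0\geq-1\ \text{ on }E_0,\qquad B_0=-2\ \text{ on }E_1.
\end{equation}

\begin{lemma}\label{lem:op}
If $\epsilon_0$ is small and $T_*$ is large, then the following hold for
$\tau\geq T$.
\begin{enumerate}
\item For $e\in E\oplus E_1$,
\[
 \|(\cL-L)e\|\leq C\tau^{-1}\|e\|,\qquad
 \|(\cL^*-L-\tau^{-1}B)e\|\leq C\tau^{-4/3}\|e\|.
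\]
\item For $f\in E_-\cap H^2$ we have
$\langle\cL f,f\rangle\leq-\frac1{2n}\|f\|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $R_a=\rho_a-\varrho-\tau^{-1}q$ for $a=0,1$. Then
$\|R_a\|\leq2\tau^{-3/2}$ by \eqref{eq:normal}, and
$|\nabla^jR_a|\leq C_j(1+|y|^2)$ by \eqref{eq:Cj}. In particular $R_a$ is bounded
in every $H^j$, and interpolation gives $\|R_a\|_{H^j}\leq C_j\tau^{-4/3}$.
Iterating the Gaussian inequality
\begin{equation}\label{eq:hardy}
 \|(1+|y|)f\|\leq C\|f\|_{H^1},
\end{equation}
we get $\|(1+|y|)^b\nabla^jR_a\|\leq C_{b,j}\tau^{-4/3}$ for all $b,j$.

The quadratic part of \eqref{eq:radial} in $f=\rho-\varrho$ is
\[
 -\varrho^{-3}\big(2f\Delta_\theta f+mf^2+|\nabla_\theta f|^2\big).
\]
Since $q$ does not depend on $\theta$, the linearization of this expression at
$f=\tau^{-1}q$ is $\tau^{-1}B$. By Taylor's theorem, the coefficients of
$\cL-L-\tau^{-1}B$ and their first two derivatives are bounded by
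\[
 C(1+|y|)^4\Big(\tau^{-2}+\sum_{j\leq4}\big(|\nabla^jR_0|+|\nabla^jR_1|\big)\Big).
\]
The function $e$ is a polynomial, and taking the adjoint introduces only these
derivatives and powers of $y$. Both estimates follow.

(2) Integrating by parts in the Gaussian measure, we can write
\[
 \langle\cL f,f\rangle=\int-\mathsf a(\nabla f,\nabla f)
 +f\,\mathsf b\cdot\nabla f+\mathsf cf^2 .
\]
Here $\mathsf a\geq C^{-1}$ and $|\mathsf c|\leq C$. Each term of $\mathsf b$
contains a factor of $\nabla\rho_0$ or $\nabla\rho_1$, so
$|\mathsf b|\leq C(\epsilon_0+\tau^{-1/2})(1+|y|)$. By \eqref{eq:hardy} the middle
term is at most $C(\epsilon_0+\tau^{-1/2})\|f\|_{H^1}^2$. The estimates for $R_a$
show that as $\tau\to\infty$, the coefficients $\mathsf a,\mathsf c$ converge
locally uniformly to those of $L$.

If (2) failed along a sequence with $\epsilon_0\to0$ and $\tau\to\infty$, the
corresponding $f\in E_-$, normalized in $L^2$, would be bounded in $H^1$. The
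embedding $H^1\subset L^2$ is compact, so they would subconverge to a unit vector
$f\in E_-$. By lower semicontinuity of the gradient term,
$\langle Lf,f\rangle\geq-\frac1{2n}$, which contradicts $L\leq-\frac1n$ on $E_-$.
\end{proof}

\subsection{Conclusion of the argument}
\begin{proof}[Proof of Proposition~\ref{prop:cone}]
Let $x_+,x_0,x_1,x_-$ be the norms of the components of $w$ in
$E_+,E_0,E_1,E_-$, and let $S$ be their sum. By Lemmas~\ref{lem:F} and
\ref{lem:op} and by \eqref{eq:B0}, for almost every $\tau>T$ we have
\begin{align*}
 x_+'&\geq\tfrac12x_+-C\tau^{-1}S-\beta,\\
 x_0'&\geq-\tau^{-1}x_0-C\tau^{-1}(x_++x_-)-C\tau^{-4/3}S-\beta,\\
 x_1'&\leq-2\tau^{-1}x_1+C\tau^{-1}(x_++x_-)+C\tau^{-4/3}S+\beta,\\
 x_-'&\leq-\tfrac1{2n}x_-+C\tau^{-1}S+\beta.
\end{align*}
The first three inequalities come from
$\langle\cL w,e\rangle=\langle w,\cL^*e\rangle$. For the last, with $w_-$ the
component in $E_-$, we use
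$\langle\cL w,w_-\rangle=\langle\cL w_-,w_-\rangle+\langle(\cL-L)(w-w_-),w_-\rangle$.

We may take $C\geq1$. Let $\delta=1/(16C)$, and set
\[
 D=\delta x_++x_0-x_1-\delta x_- .
\]
Then, for another constant $C'$,
\begin{align*}
 D'+\frac5{4\tau}D\geq{}&\Big(\frac\delta{2n}-\frac{C'}\tau\Big)(x_++x_-)\\
 &+\frac1\tau\Big(\frac14-2C\delta-2C\tau^{-1/3}\Big)(x_0+x_1)-4\beta .
\end{align*}
If $T_*$ is large, both brackets are positive, so
$(\tau^{5/4}D)'\geq-4\tau^{5/4}\beta$. On the other hand
$\|w\|\leq2\tau^{-3/2}$ by \eqref{eq:normal}, so $\tau^{5/4}D\to0$ as
$\tau\to\infty$. Integrating from $T$ to $\infty$ gives
\[
 D(T)\leq4T^{-5/4}\int_T^\infty\tau^{5/4}\beta\,d\tau\leq C''\omega e^{-2T}.
\]
This implies \eqref{eq:cone}.
\end{proof}

\section{Finding transverse initial perturbations}\label{sec:transverse}
Let $\cZ(d_1,\dots,d_J)$ be the set of $\iota\in\Ecyl$ whose flow has, at a common
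time $t\leq\Td(\iota)$, distinct singular points of nullities $d_1,\dots,d_J$.
Since $\Ecyl$ is open, Theorem~\ref{thm:strata} follows from the next result.

\begin{prop}\label{prop:strata}
The set $\cZ(d_1,\dots,d_J)$ has codimension at least the number $c$ in
\eqref{eq:c}.
\end{prop}
\begin{proof}
Fix types $(k_j,\ell_j)$ with $k_j-\ell_j=d_j$, and an integer $T_0$. Let $G$ be
the manifold of markings
\[
 g=\big(t_*,(x_j,Y_j,Y_j'')_{j=1}^J\big),
\]
where $t_*>0$, the $x_j\in\R^{n+1}$ are distinct, and
$Y_j''\subset Y_j\subset\R^{n+1}$ are subspaces of dimensions $d_j$ and $k_j$. Let
$\hat\cZ$ consist of the pairs $(\iota,g)$ such that $\iota\in\Ecyl$,
$t_*\leq\Td(\iota)$, and each $(x_j,t_*)$ is a singular point in
$(k_j,\ell_j)$-normal form from time $T_0$, with axis $Y_j$ and null space
$Y_j''$. By Theorem~\ref{thm:SX}, the projections of countably many such sets
cover $\cZ(d_1,\dots,d_J)$.

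Let $E^j$ be the space $E$ of Section~\ref{sec:cone} for the type $(k_j,\ell_j)$,
and put $\mathbf E=\bigoplus_jE^j$, with norm $|e|=\max_j\|e_j\|$. We have
\[
 \dim G=1+\sum_j\big(n+1+k_j(n+1-k_j)+\ell_jd_j\big),
\]
so \eqref{eq:dimE} gives $\dim\mathbf E=\dim G+c$. Fix $(\iota,g)\in\hat\cZ$. By
Lemma~\ref{lem:criterion}, it is enough to find an injective linear map
$e\mapsto h_e$ from $\mathbf E$ to $\cD$ whose image contains no secant direction
at $(\iota,g)$.

\medskip\noindent\emph{Construction of $h_e$.}
Take $\cW,\Phi,C_1$ from Section~\ref{sec:lip}. Let $T$ be large, and such that the
flow is smooth at time $t_1=t_*-e^{-T}>0$. This is possible because there are only
countably many singular times before $\Td$. Below, constants $C$ do not depend on
$T$. For large $T$, the $J$ regions of Definition~\ref{defn:normal} with
$\tau\geq T-1$ correspond to disjoint subsets of space-time, compactly contained
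in $\cW$.

For $e\in\mathbf E$ define $\psi_e$ on $N_{t_1}$ as follows. On the $j$th region,
in the rescaled coordinates at time $T$, set
\[
 \psi_e=e^{-T/2}\langle\nu,(0,\theta)\rangle\,\chi\,e_j,
\]
and set $\psi_e=0$ elsewhere. Here $|\langle\nu,(0,\theta)\rangle|\geq\frac12$. So
$\psi_e$ is the normal variation corresponding to the variation $\chi e_j$ of the
radial function. The map $e\mapsto\psi_e$ is linear and injective. We have
$|\psi_e|\leq CTe^{-T/2}|e|$, while $\Phi\geq C^{-1}e^{T/2}$ on the support of
$\psi_e$ by \eqref{eq:Hlower}. Hence $|\psi_e|\leq|e|\Phi$ for large $T$.

Since $t_1<\Td$, we can apply Lemma~\ref{lem:dense} to the images of a basis of
$\mathbf E$. For any $\kappa>0$ this gives a linear map $e\mapsto h_e\in\cD$ with
\[
 |\cP_{t_1}h_e-\psi_e|\leq\kappa|e|\qquad\text{on }N_{t_1}.
\]
We choose $\kappa\leq\min\{e^{-3T},\inf_{N_{t_1}}\Phi\}$, and small enough that the
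map is injective. In particular $|\cP_{t_1}h_e|\leq2|e|\Phi$.

\medskip\noindent\emph{No $h_e$ is a secant direction.}
Suppose otherwise, with sequences $(\iota_i,g_i)$, $(\tilde\iota_i,\tilde g_i)$ and
$\gamma_i$. Rescaling $\gamma_i$, we may assume that $|e|=1$. Choose $j$ with
$\|e_j\|=1$.

The markings $g_i,\tilde g_i$ differ by $o(\gamma_i)$. So there are rigid motions,
within $o(\gamma_i)$ of the identity, taking the $j$th point, axis and null space
of $\tilde g_i$ to those of $g_i$. We compose $\tilde\iota_i$ with these motions,
which does not change the limit of $\gamma_i^{-1}(\tilde\iota_i-\iota_i)$.
Corollary~\ref{cor:lin} then gives, for large $i$,
\begin{equation}\label{eq:two}
 \eta_i/\gamma_i\to\cP_{t_1}h_e\ \text{ at time }t_1,\qquad
 |\sigma_i|\leq3C_1\gamma_i\ \text{ for }t\geq t_1.
\end{equation}
Next we translate the second flow in time by $o(\gamma_i)$, so that the two marked
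times become equal, say to $t_*^i$. This changes $\sigma_i$ and
$\eta_i(\cdot,t_1)$ by $o(\gamma_i)$, so \eqref{eq:two} persists with $4C_1$ in
place of $3C_1$.

The two flows are now in normal form from time $T_0$ at the same point and in the
same coordinates. We can choose these coordinates to converge to those used for
$\iota$ at $(x_j,t_*)$. Apply Proposition~\ref{prop:cone} with
$\omega=4C_1\gamma_i$, at the rescaled time $T_i=-\log(t_*^i-t_1)\to T$. By
\eqref{eq:two}, the corresponding functions $w_i(\cdot,T_i)/\gamma_i$ converge
uniformly to
\[
 w=\frac{e^{T/2}\chi\,\cP_{t_1}h_e}{\langle\nu,(0,\theta)\rangle}
 =\chi^2e_j+O(\kappa e^{T/2}).
\]
Since $e_j$ is a polynomial and $\chi=1$ for $|y|\leq5\sqrt T$, it follows that
$\|w-e_j\|\leq Ce^{-2T}$. Divide \eqref{eq:cone} by $\gamma_i$ and pass to the
limit. As $e_j\in E^j$, we obtain
\[
 1-Ce^{-2T}\leq\|\Pi_Ew\|\leq C_2\big(\|w-\Pi_Ew\|+4C_1e^{-2T}\big)\leq Ce^{-2T}.
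\]
This is impossible if $T$ was chosen large enough.
\end{proof}

\section{Surfaces in $\R^3$ and the proof of the main theorem}\label{sec:R3}
To remove the hypothesis on the singularities when $n=2$, we prove the following.

\begin{prop}\label{prop:R3}
If $n=2$, then $\cE\setminus\Ecyl$ has codimension at least one.
\end{prop}

For $\iota\notin\Ecyl$ we consider the outermost flow $\cN$. By
Bamler--Kleiner~\cite[Theorems 1.1 and 1.2]{BK23}, each of its tangent flows is,
for $t<0$, a smooth properly embedded shrinker of multiplicity one. By the
uniqueness of spherical and cylindrical tangent flows, $\cN$ has a singular point
$X$ at which no tangent flow is a plane, a sphere or a cylinder.

Write $\Theta(\cN,X,r)$ for the Gaussian density ratio at scale $r$,
$\Theta(\cN,X)$ for its limit as $r\to0$, $t(X)$ for the time of $X$, and
$|X-X'|$ for parabolic distance. The next lemma is a version of the density drop
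argument of \cite{CCMS24b,CCMS24c}. We give the proof since we need it for
arbitrary pairs of flows.

\begin{lemma}\label{lem:drop}
Given $\cN,X$ as above and $\lambda<\infty$, there is $\epsilon>0$ with the
following property. Let $\cN'$ be a flow with entropy at most $\lambda$. Suppose
that $X'\in\cN'$ and $0<r\leq\epsilon$ satisfy $|X'-X|\leq\epsilon r$ and
\[
 \Theta(\cN,X)-\epsilon\leq\Theta(\cN',X')\leq\Theta(\cN',X',r)
 \leq\Theta(\cN,X)+\epsilon .
\]
Then $\cN'$ meets $\cN$ at some time $t\geq t(X)/2$.
\end{lemma}
\begin{proof}
Suppose that $\cN_i',X_i'$ are counterexamples with $\epsilon_i\to0$. Then
$X_i'\neq X$, and we rescale about $X$ so that $|X_i'-X|$ becomes $1$. Along a
subsequence, $\cN$ converges smoothly for $t<0$ to a tangent flow
$\sqrt{-t}\,\Gamma$, the points $X_i'$ converge to
$X_\infty=(x_\infty,t_\infty)\neq(0,0)$, and $\cN_i'$ converges to an ancient
integral Brakke flow. All the density ratios of this limit at $X_\infty$ equal the
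Gaussian area $F(\Gamma)$.

We use the Frankel property, that the supports of any two nonzero shrinkers
intersect (see \cite{CCMS24}). In particular $\Gamma$ is connected, and bounds two
regions. On compact subsets of $\{t<0\}$, each $\cN_i'$ splits into its parts on
the two sides of $\cN$. So for $t<\min\{0,t_\infty\}$ the limit is a sum of two
Brakke flows, one in each closed region bounded by $\sqrt{-t}\,\Gamma$. Their
density ratios at $X_\infty$ are monotone and have constant sum, so both flows are
self-similar about $X_\infty$. Choose a nonzero one, and write it as
$x_\infty+\sqrt{t_\infty-t}\,W$. Here $W$ is an integral varifold, stationary for
$F$, with $F(W)\leq F(\Gamma)$.

Letting $t\to-\infty$ shows that the support of $W$ lies weakly on one side of
$\Gamma$. It meets $\Gamma$ by the Frankel property, so it contains $\Gamma$ by the
strong maximum principle of Solomon--White~\cite{SW89}. As $F(W)\leq F(\Gamma)$, we
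get $W=\Gamma$. Therefore, for small $a>0$, the surfaces
$ax_\infty+\sqrt{1+a^2t_\infty}\,\Gamma$ lie weakly on a fixed side of $\Gamma$.

Since $\Gamma$ is not a plane, sphere or cylinder, its mean curvature changes sign,
and the top of the spectrum of
$L_\Gamma=\Delta-\frac12x\cdot\nabla+|A|^2+\frac12$ is greater than $1$, by
\cite[Theorem 0.17 and Section 9]{CM12}. If $x_\infty=0$, then $t_\infty\neq0$, and
letting $a\to0$ shows that $\langle x,\nu\rangle=2H$ does not change sign, a
contradiction. If $x_\infty\neq0$, then $f=\langle x_\infty,\nu\rangle$ does not
change sign, and $L_\Gamma f=\frac12f$. A positive solution of this equation would
bound the spectrum above by $\frac12$. So $f\equiv0$ by the strong maximum
principle, and $\Gamma$ splits off a line. Then $\Gamma$ is a plane or a cylinder
by \cite{AL86}, again a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:R3}]
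For each $\iota\notin\Ecyl$ choose $X$ as above, an integer $\lambda$ bounding the
entropy, and a rational $\epsilon$ as in Lemma~\ref{lem:drop}. Then choose a
rational $r\leq\epsilon$, with $r^2<t(X)$, such that
$\Theta(\cN,X,r)\leq\Theta(\cN,X)+\epsilon/2$. Divide $\cE\setminus\Ecyl$ into
countably many classes, in each of which $\lambda,\epsilon,r$ are constant, the
densities differ by at most $\epsilon/2$, and the points $X$ are within
$\epsilon r$ of each other. By Lemma~\ref{lem:drop}, the flows of any two members
of a class meet at a time $t\geq t(X)/2$, where $X$ belongs to the first of them.

We apply Lemma~\ref{lem:criterion} to a class, with $G$ a point. Given $\iota$ in
the class, choose $t_1>0$ such that all flows with initial data near $\iota$ are
smooth on $[0,2t_1]$. By Lemma~\ref{lem:dense} there is $h\in\cD$ with
$\cP_{t_1}h>0$. Suppose that a nonzero multiple $h'$ of $h$ is a secant direction.
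As at the start of the proof of Corollary~\ref{cor:lin}, we have
$\eta_i/\gamma_i\to\cP_{t_1}h'$ uniformly at time $t_1$. So for large $i$ the two
flows are disjoint at time $t_1$. By the avoidance principle they are disjoint for
all $t\geq t_1$. This is a contradiction, since their singular points occur after
time $2t_1$. Thus we can take $\cF=\R h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the flow from $\iota\in\Ecyl$ is not Morse. Either $\Td<\infty$ and
there is a degenerate singularity at time $\Td$, or $\Td=\infty$ and two
singularities of nullity zero occur at the same time. Hence
\[
 \iota\in\cZ(0,0)\cup\bigcup_{d\geq1}\cZ(d).
\]
This set has codimension at least one by Proposition~\ref{prop:strata}. If all the
$\iota_s$ lie in $\Ecyl$, then so do the $\iota_s+h$ for small $h$. If $n=2$ we use
Proposition~\ref{prop:R3} as well. In both cases the bound on $Z$ follows, and $Z$
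is compact because the Morse condition is open.

For sharpness, take a two-convex dumbbell made of two round spheres joined by a
thin tube. By \cite{BHH21} it is joined to a round sphere by a path $\iota_s$,
$s\in[0,1]$, of two-convex embeddings. Any small perturbation of this path is mean
convex, so it lies in $\Ecyl$. At one end the hypersurface is convex, and its flow
has one singular point \cite{H84}. At the other end, compare with two inscribed
spheres and a small Angenent torus~\cite{A92} around the tube. This shows that the
flow becomes singular before it becomes extinct, so it has at least two singular
points. The number of singular points is locally constant among flows without
degenerate singularities. Hence some flow along the perturbed path has a
degenerate singularity.

Now regard $\iota_{s_1}$ as a family over $[0,1]^p$. After any small perturbation,
$Z$ meets every segment of the cube parallel to the first axis. Projecting along
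this axis gives $\cH^{p-1}(Z)\geq1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:path}]
By openness there is $\delta>0$ such that the flows from all sufficiently small
perturbations of $\iota_s$ are Morse when $s\notin[\delta,1-\delta]$. Choose a
smooth function $\zeta(s)$ that vanishes at $0$ and $1$ and equals $1$ on
$[\delta,1-\delta]$. Then $\iota_s+\zeta(s)h$ has the required properties, for a
small $h$ given by Theorem~\ref{thm:main}.
\end{proof}

\end{document}
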